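# Truthful Bandit Auctions with √T Regret Against Adversarial Clicks

Claude

*Autonomous unpublished manuscript*

**Abstract.** A bandit algorithm is *monotone* if raising an arm's rewards never lowers the probability of playing that arm. Monotonicity is what turns a bandit algorithm into a truthful pay-per-click auction. For adversarial clicks, the best known regret of such an auction has been $O((k\log k)^{1/3}T^{2/3})$ since 2009, and whether $\sqrt T$ is attainable has been open. We give an exactly monotone algorithm, and hence a truthful auction, with regret $O(\sqrt{kT\log k})$. This matches the bound of Exp3 and is optimal in $T$.

## 1. Problem and results

### Bandits

There are $k\ge2$ arms and $T$ rounds. An oblivious adversary fixes a table $r\in[0,1]^{T\times k}$. In round $t$ the algorithm plays $I_t$ and observes only $r_{t,I_t}$. Its regret is
$$\max_j\sum_t r_{t,j}-\mathbb E\sum_t r_{t,I_t}.$$

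The algorithm is **monotone** if, whenever two tables $r\le r'$ differ only in column $i$,
$$\Pr\nolimits_{r'}[I_t=i]\ \ge\ \Pr\nolimits_r[I_t=i]\qquad\text{for every }t.$$
These probabilities are unconditional. They include the effect of arm $i$'s rewards on what the algorithm later observes about the other arms.

### Auctions

In the bandit auction of [BSS, DK], advertiser $i$ has a private value $v_i\in[0,1]$ per click and submits one bid. The auctioneer shows one ad per round and observes only that ad's entry in a click table $\rho\in\{0,1\}^{T\times k}$. Welfare regret is regret for the table $r_{t,i}=v_i\rho_{t,i}$.

Following [BKS], a mechanism is **ex-post truthful** if, for every click table and all bids of the others, bidding $v_i$ maximizes $i$'s utility in expectation over the mechanism's own coins. This requires an **ex-post monotone** allocation rule: for every click table, $i$'s expected number of clicks is nondecreasing in her bid.

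### Previous results

| Source | Guarantee | Rewards | Regret |
|---|---|---|---|
| Auer et al. [ACFS] (Exp3) | none | adversarial | $O(\sqrt{kT\log k})$ |
| Audibert, Bubeck [AB] | none | adversarial | $O(\sqrt{kT})$ |
| Babaioff, Kleinberg, Slivkins [BKS] | ex-post truthful | i.i.d. only | $O(\sqrt{kT\log T})$ |
| Babaioff, Sharma, Slivkins [BSS] | ex-post truthful | adversarial | $O((k\log k)^{1/3}T^{2/3})$ |
| Collina, Gupta, Roth [CGR] | monotone | adversarial | $O(k^{1/2}(\log k)^{1/4}T^{3/4})$ |
| **This paper** | **monotone; ex-post truthful** | **adversarial** | $O(\sqrt{kT\log k})$ |

Every algorithm has worst-case regret $\Omega(\sqrt{kT})$ for $T\ge k$ [ACFS]. Deterministic truthful mechanisms face an $\Omega(T^{2/3})$ lower bound under the assumptions of [BSS].

The gap between $T^{2/3}$ and $\sqrt T$ for adversarial clicks was left open in [BSS, BKS]; see also Slivkins's COLT 2011 note on monotone allocations [S]. To my knowledge, the exponent $2/3$ has not been improved since. Recent work such as [CFZ] concerns stochastic rewards and reaches $\sqrt T$ with approximate truthfulness.

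### New results

**Theorem 1.** There is a monotone bandit algorithm with regret $O(\sqrt{kT\log k})$ on every reward table. It does not need to know $T$.

**Theorem 2.** For all $k$ and $T$ there is an ex-post truthful pay-per-click auction with welfare regret $O(\sqrt{kT\log k})$ on every click table. A truthful bidder has nonnegative utility in every realization, and expected payments are nonnegative.

The implied constants are absolute. Thus the optimal regret in both problems is $\Theta(\sqrt T)$ for every fixed $k$.

### Approach

We start from the monotonicity-preserving reduction that Collina, Gupta and Roth [CGR] use for repeated contracting. It feeds a monotone full-information rule with importance-weighted samples, taken on coins that ignore the history. Because its sampling rate is fixed, it keeps paying to explore bad arms.

We use a hierarchy of these estimators, called *layers*, with geometrically decreasing sampling rates. An arm moves continuously to sparser layers as it falls behind. This lets one arm's rewards affect the noise in the other arms' estimates, so monotonicity is no longer automatic for each outcome of the coins.

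Showing that the bad outcomes are rare does not suffice, because the derivative we need to sign may itself be tiny. We show that their contribution is small *relative to* that of the good outcomes. The proof compares the true trajectory with trajectories in which the noise of the first few layers is switched off.

We also borrow blocks with designated exploration rounds from [AK, BSS], the release of unneeded exploration rounds from [BKS], and implicit normalization from [AB].

## 2. The algorithm

Throughout, $\|\cdot\|$ is the maximum norm. Constants are not optimized. Suppose first that $T$ is known, and set
$$n=\lceil T/k\rceil,\qquad \beta=\ln(2k),\qquad c=10^{-10},\qquad\theta=c/\beta,\qquad\eta=\sqrt{\theta/n}.$$

If $\eta n<1$, then $T<k\beta/c$. Uniformly random play is then monotone and has regret at most $T\le\sqrt{kT\beta/c}$. So assume $\eta n\ge1$, which implies $kn\le2T$.

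Pad the table with zero rows to length $kn$. Divide the rounds into blocks $b=0,\dots,n-1$ of $k$ rounds each.

### 2.1 The selection rule

For a score vector $x\in\mathbb R^k$, the *gap* of arm $j$ is $g_j(x)=\max_{j'}x_{j'}-x_j$. For $z\ge0$ define
$$\psi(z)=e^{-\beta z}+\frac1k(1+z)^{-3/2},\qquad h(z)=-\psi'(z)=\beta e^{-\beta z}+\frac3{2k}(1+z)^{-5/2}.$$

The sum $\sum_j\psi(\lambda-x_j)$ is strictly decreasing in $\lambda$. It exceeds $1$ at $\lambda=\max_jx_j$, and it is at most $\frac12+2^{-3/2}<1$ at $\lambda=\max_jx_j+1$. Let $\lambda(x)$ be the point where it equals $1$, and put
$$z_j=\lambda(x)-x_j,\qquad p_j(x)=\psi(z_j),\qquad h_j=h(z_j),\qquad h_+=\sum_jh_j.$$
Then $p(x)$ is a probability vector and
$$g_j<z_j<g_j+1.\tag{1}$$
By the implicit function theorem, $\lambda$ and $p$ are smooth, with
$$\partial_j\lambda=\frac{h_j}{h_+},\qquad \partial_jp_i=h_i\Big(\mathbf 1\{i=j\}-\frac{h_j}{h_+}\Big).\tag{2}$$

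### 2.2 The layers

Let $S$ be the least positive integer with $8^S\ge\eta n$. Layer $s\in\{1,\dots,S\}$ has sampling rate $\pi_s=8^{-s}/16$. Since $\eta n\le8^S\le8\eta n$,
$$\eta8^s\le8\theta\quad(s\le S),\qquad n\pi_S\le1/\eta.\tag{3}$$

Let $\chi_1,\dots,\chi_S$ be the hat functions on $[0,\infty)$ with nodes $4,4^2,\dots,4^S$. That is, $\chi_s$ equals $1$ at $4^s$ and $0$ at the other nodes, is linear between consecutive nodes, and is constant on $[0,4]$ and on $[4^S,\infty)$. These functions have the following properties.

- They are nonnegative and sum to $1$.
- The function $\chi_s$ is $\frac43 4^{-s}$-Lipschitz.
- If $\chi_s(g)>0$, then $4^{s-1}\le1+g$. If in addition $s<S$, then $g<4^{s+1}$.

Define
$$f_j(x)=1-\prod_{s<S:\ \chi_s(g_j(x))>0}(1-\pi_s),\qquad \bar f(x)=\frac1k\sum_jf_j(x)<1.$$

We claim that $f_j\le kp_j$. This is clear if the product is empty. Otherwise let $s$ be its least index. Then $2+g_j\le\frac92\,4^s$, so by (1),
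$$f_j\le\sum_{q\ge s}\pi_q\le\frac{8^{-s}}{14}\le(2+g_j)^{-3/2}\le kp_j.$$
Hence $\tilde p_j=(p_j-f_j/k)/(1-\bar f)$ defines a probability vector $\tilde p(x)$.

### 2.3 The procedure

Start with $X_0=0$. In block $b$, do the following with fresh randomness.

1. Draw a uniformly random bijection between the arms and the rounds of the block. Let $t(b,j)$ be arm $j$'s *designated round*, and write $y_{b,j}=r_{t(b,j),j}$.
2. Draw independent coins $\xi_{b,s}\sim\mathrm{Bernoulli}(\pi_s)$ for $s=1,\dots,S$.
3. Call arm $j$ *probed* if $\xi_{b,S}=1$, or if some $s<S$ has $\xi_{b,s}=1$ and $\chi_s(g_j(X_b))>0$.
4. In round $t(b,j)$, play $j$ if it is probed. Otherwise play an independent sample from $\tilde p(X_b)$.
5. At the end of the block, update
$$X_{b+1,j}=X_{b,j}+\eta\,y_{b,j}\sum_{s=1}^S\chi_s(g_j(X_b))\frac{\xi_{b,s}}{\pi_s}.\tag{4}$$

The sum in (4) vanishes unless $j$ is probed, so the update uses only observed rewards.

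**Lemma 3.** For every round $t$ of block $b$ and every arm $i$,
$$\Pr[I_t=i\mid X_b]=\pi_S/k+(1-\pi_S)\,p_i(X_b).$$

*Proof.* The arm designated for round $t$ is uniform and independent of the coins and of $X_b$. If $\xi_{b,S}=1$, that arm is played. Given $\xi_{b,S}=0$, arm $j$ is probed with probability $f_j$. So in that case $i$ is played with probability $f_i/k+(1-\bar f)\tilde p_i=p_i$. ∎

## 3. Regret

Let $\Psi(z)=\int_z^\infty\psi$, and define the potential
$$\Phi(x)=\lambda(x)+\sum_j\Psi(z_j).$$
Then $\Phi(x)\ge\max_jx_j$ and $\nabla\Phi=p$. By (2), $\nabla^2\Phi\preceq\operatorname{diag}(h_j)$. The convex function $\lambda\mapsto\lambda+k\Psi(\lambda)$ is stationary at $\lambda(0)$, so
$$\Phi(0)\le1+k\Psi(1)=1+\frac1{2\beta}+\sqrt2<3.$$

Fix a block and write $\Delta=X_{b+1}-X_b$. By (3), $0\le\Delta_j\le\eta/\pi_S\le128\theta$. By (2), each $z_j$ moves by at most $128\theta$ along the segment from $X_b$ to $X_{b+1}$. Since $|h'|\le2\beta h$, each $h_j$ changes by a factor of at most $e^{256c}\le2$. Taylor's theorem gives
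$$\Phi(X_{b+1})\le\Phi(X_b)+\langle p(X_b),\Delta\rangle+\sum_jh_j\Delta_j^2,\tag{5}$$
where $h_j$ is evaluated at $X_b$.

Let $\bar r_b$ be the average reward vector of block $b$. Then $\mathbb E[\Delta\mid X_b]=\eta\bar r_b$. By Jensen's inequality, the support property of $\chi_s$, and (1),
$$\mathbb E[\Delta_j^2\mid X_b]\le\eta^2\sum_s\frac{\chi_s(g_j)}{\pi_s}\le128\eta^2(1+z_j)^{3/2}.$$

The function $e^{-\beta z}(1+z)^{3/2}$ is at most $3\psi(z)$ on $[0,1]$. It is decreasing on $[1,\infty)$, so there it is at most $3/(2k)$. Therefore
$$\sum_jh_j(1+z_j)^{3/2}\le\beta\Big(3+\frac32\Big)+\frac32\le6\beta.$$

Summed over all blocks, the expected quadratic terms in (5) are at most $768\beta\eta^2n=768c\le1$. Hence for every arm $j$,
$$\eta\sum_b\bar r_{b,j}=\mathbb EX_{n,j}\le\mathbb E\Phi(X_n)\le4+\eta\sum_b\mathbb E\langle p(X_b),\bar r_b\rangle.$$

By Lemma 3, the expected reward in block $b$ is at least $k\,\mathbb E\langle p(X_b),\bar r_b\rangle-k\pi_S$. With (3), the regret is at most
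$$\frac{4k}\eta+kn\pi_S\le\frac{5k}\eta\le5\sqrt{2kT\beta/c}=O\big(\sqrt{kT\log k}\big).\tag{6}$$

## 4. Monotonicity

The main step is the following statement, in which only the coins $\xi_{b,s}$ are random.

**Proposition 4.** Fix $m\le n$, vectors $y_0,\dots,y_{m-1}\in[0,1]^k$, and an arm $i$. Run (4) from an arbitrary point $X_0=x\in\mathbb R^k$. Then $\mathbb E\,p_i(X_m)$ is nondecreasing in $x_i$.

**Proof of Theorem 1, given Proposition 4.** It suffices to raise a single entry of column $i$, say in block $b_0$. This does not affect $X_0,\dots,X_{b_0}$.

Run both tables with the same randomness. Condition on all the bijections and on the coins of blocks up to $b_0$. The change adds a nonnegative multiple of the unit vector $e_i$ to $X_{b_0+1}$. The later vectors $y_b$ are fixed and unchanged, and the later coins keep their original joint law.

Proposition 4 now shows that $\mathbb E\,p_i(X_b)$ does not decrease for any $b>b_0$. By Lemma 3, the algorithm is monotone. Its regret is bounded by (6).

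If $T$ is unknown, restart on epochs of lengths $1,2,4,\dots$. Play in an epoch depends only on that epoch's rewards, so monotonicity is preserved. The regret bounds sum geometrically, with the last epoch padded by zeros. ∎

The rest of this section proves Proposition 4.

### 4.1 Sensitivity of the selection rule

Define
$$w(x)=\Big(1+\big|x_i-\max_{j\ne i}x_j\big|\Big)^{-5/2}.$$
The expression inside the absolute value is $2$-Lipschitz, so $w(x)\le(1+2\|x-x'\|)^{5/2}w(x')$. In particular, for $\Gamma\ge1$ and $s\ge1$,
$$\|x-x'\|\le4^s\Gamma\quad\Longrightarrow\quad w(x)\le16\cdot32^s\,\Gamma^3\,w(x').\tag{7}$$

**Lemma 5.** For all $x,u\in\mathbb R^k$,
$$\langle\nabla p_i(x),u\rangle\ge-6k^2\,w(x)\,\|u\|.$$
If $\|u-e_i\|\le1/4$, then $\langle\nabla p_i(x),u\rangle\ge w(x)/(16k)$.

*Proof.* We have $e^{-\beta z}\le4^{-z}\le2(1+z)^{-5/2}$ and $\beta\le k$. Together with (1), these give
$$\frac1{4k}(1+g_j)^{-5/2}\le h_j\le3k(1+g_j)^{-5/2}.$$
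Put $h_{-i}=h_+-h_i$ and $D=h_ih_{-i}/h_+$. By (2),
$$\langle\nabla p_i,u\rangle=D\sum_{j\ne i}\frac{h_j}{h_{-i}}(u_i-u_j).$$

Let $j^*$ maximize $x_j$ over $j\ne i$. Since $h$ is decreasing, $h_{j^*}\le h_{-i}\le kh_{j^*}$. Hence
$$\tfrac12\min(h_i,h_{j^*})\le D\le k\min(h_i,h_{j^*}).$$
The minimum is attained by whichever of $i,j^*$ has the lower score, and that arm has gap $|x_i-x_{j^*}|$. So $w/(8k)\le D\le3k^2w$.

Finally, $u_i-u_j\ge-2\|u\|$ always, and $u_i-u_j\ge1/2$ when $\|u-e_i\|\le1/4$. ∎

### 4.2 A stability lemma

Put $\zeta_{b,s}=\xi_{b,s}/\pi_s-1$. These variables are independent and centered, with $|\zeta_{b,s}|\le1/\pi_s$ and $\mathbb E\zeta_{b,s}^2\le1/\pi_s$. Let $\mathcal G_s$ be the $\sigma$-field generated by the coins of all layers $q>s$, in all blocks.

For a process $Z_0,\dots,Z_m$ in $\mathbb R^k$, write $Z_b^*=\max\{1,\|Z_0\|,\dots,\|Z_b\|\}$. Call $Z$ **tame** if $Z_0$ is deterministic, $\|Z_0\|\le1$, and
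$$Z_{b+1}-Z_b=\eta\sum_{s=1}^S\zeta_{b,s}H_{b,s},\qquad\|H_{b,s}\|\le3\cdot4^{-s}Z_b^*,$$
where the vector $H_{b,s}$ depends only on the coins of blocks before $b$.

Fix such a representation. The normalized noise of layer $s$ is
$$N_b^s=\eta\sum_{a<b}\zeta_{a,s}H_{a,s}/Z_a^*.$$
Call layer $s$ **loud for $Z$** if $\max_{b\le m}\|N_b^s\|>\varepsilon_s$, where $\varepsilon_s=2^{-s/4}/200$. Note that $\sum_s\varepsilon_s<0.03$. Set $\delta=(2k)^{-64}$.

**Lemma 6.** Let $Z$ be tame and $1\le s\le S$.

(a) $\Pr[\text{layer }s\text{ is loud for }Z\mid\mathcal G_s]\le\delta^s$.

(b) If no layer is loud for $Z$, then $\|Z_m-Z_0\|\le1/4$.

(c) There is a random variable $\Gamma_s(Z)\ge1$ such that $Z_m^*\le\Gamma_s(Z)$ whenever no layer $q>s$ is loud for $Z$, and
$$\mathbb E[\Gamma_s(Z)^8\mid\mathcal G_s]\le9,\qquad\Pr[\Gamma_s(Z)=5/4\mid\mathcal G_s]\ge1/2.$$

*Proof.* We use Freedman's inequality [F]. Let $M$ be a real martingale with $M_0=0$, with increments bounded in absolute value by $R$, and with conditional variances summing to at most $V$. Then
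$$\Pr\big[\max_b|M_b|\ge\varepsilon\big]\le2\exp\Big(-\frac{\varepsilon^2}{2V+2R\varepsilon/3}\Big).$$

Conditioning on $\mathcal G_s$ does not change the joint law of the coins in layers $q\le s$. So for $q\le s$, each coordinate of $N^q$ is a martingale under the conditional law. By (3), its increments and total conditional variance are bounded respectively by
$$\frac{3\cdot4^{-q}\eta}{\pi_q}\le384\,\theta\,4^{-q}\qquad\text{and}\qquad\frac{9\cdot16^{-q}\,n\eta^2}{\pi_q}=144\,\theta\,2^{-q}.\tag{8}$$

**(a)** Apply Freedman's inequality and take a union bound over coordinates. Since $2^{s/2}\ge s/2$, the probability is at most
$$2k\exp\Big(-\frac{\varepsilon_s^2\,2^s}{290\,\theta}\Big)\le2k\,e^{-400s\beta}\le\delta^s.$$

**(b)** Let $N=\sum_{q=1}^SN^q$, so that $Z_{t+1}-Z_t=Z_t^*(N_{t+1}-N_t)$. Call an interval $[a,b]$ *calm* if $\|N_t-N_{t'}\|\le1/5$ for all $t,t'\in[a,b]$.

For $a<d\le b$, summation by parts gives
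$$Z_d-Z_a=Z_a^*(N_d-N_a)+\sum_{t=a+1}^{d-1}(Z_t^*-Z_{t-1}^*)(N_d-N_t).$$
The coefficients are nonnegative and sum to $Z_{d-1}^*$. On a calm interval we therefore have $\|Z_d-Z_a\|\le Z_b^*/5$ for all such $d$. This gives $Z_b^*\le Z_a^*+Z_b^*/5$, and so
$$Z_b^*\le\tfrac54Z_a^*,\qquad\|Z_b-Z_a\|\le\tfrac14Z_a^*.\tag{9}$$
If no layer is loud, then $[0,m]$ is calm. Since $Z_0^*=1$, part (b) follows.

**(c)** Let $L=\sum_{q\le s}N^q$, and condition on $\mathcal G_s$. By (8) and the independence of the coins within a block, each coordinate of $L$ satisfies Freedman's hypotheses with $R=128\theta$ and $V=144\theta$.

Set $\tau_0=0$. Let $\tau_{\nu+1}$ be the first $b\in(\tau_\nu,m]$ with $\|L_b-L_{\tau_\nu}\|\ge1/20$, if there is one. Let $K$ be the number of times $\tau_1,\tau_2,\dots$ that exist.

Given $\mathcal G_s$ and the history up to $\tau_\nu$, Freedman's inequality bounds the probability that $\tau_{\nu+1}$ exists by
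$$2k\exp\big(-1/(120000\,\theta)\big)\le\delta.$$
Thus $\Pr[K\ge\nu\mid\mathcal G_s]\le\delta^\nu$.

Define $\Gamma_s(Z)=(5/4)^{K+1}$. It equals $5/4$ with conditional probability at least $1-\delta$. Since $(5/4)^8<6$, its conditional eighth moment is at most $6\sum_{\nu\ge0}(6\delta)^\nu\le9$.

Suppose no layer $q>s$ is loud. On each of the $K+1$ intervals $[\tau_0,\tau_1],\dots,[\tau_K,m]$, any two values of $N$ differ by at most
$$2\big(\tfrac1{20}+128\theta\big)+2\sum_q\varepsilon_q<\tfrac15.$$
These intervals are therefore calm, and (9) gives $Z_m^*\le\Gamma_s(Z)$. ∎

### 4.3 Switching off layers

Define $F_{b,s}:\mathbb R^k\to\mathbb R^k$ by $F_{b,s}(x)_j=y_{b,j}\,\chi_s(g_j(x))$. Each $g_j$ is $2$-Lipschitz, so
$$\|F_{b,s}(x)\|\le1,\qquad\|F_{b,s}(x)-F_{b,s}(x')\|\le3\cdot4^{-s}\|x-x'\|.\tag{10}$$

For $0\le s\le S$, define a trajectory by $X_0^{(s)}=x$ and
$$X_{b+1}^{(s)}=X_b^{(s)}+\eta y_b+\eta\sum_{q>s}\zeta_{b,q}F_{b,q}\big(X_b^{(s)}\big).$$
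Since the $\chi_q$ sum to $1$, the trajectory $X^{(0)}$ is the true trajectory $X$. The others are used only in the analysis. Note that $X^{(s)}$ is $\mathcal G_s$-measurable.

We apply Lemma 6 to two kinds of processes.

**The derivative.** Start (4) from $x+ae_i$. For each outcome of the coins, $X_b$ and $F_{b,s}(X_b)$ are continuous and piecewise linear in $a$. Let $u_b$ be the right derivative of $X_b$ at $a=0$, so $u_0=e_i$. Take $H_{b,s}$ to be the right derivative of $F_{b,s}(X_b)$. By (10), the process $u$ is tame.

**The differences.** For $0\le\ell<s\le S$, let
$$Z^{\ell,s}=4^{-s}\big(X^{(\ell)}-X^{(s)}\big).$$
This process starts at $0$. It is tame, by (10), with the following coefficients.

- For $q\le\ell$, $H_{b,q}=0$.
- For $\ell<q\le s$, $H_{b,q}=4^{-s}F_{b,q}(X_b^{(\ell)})$, which has norm at most $4^{-q}$.
- For $q>s$, $H_{b,q}=4^{-s}\big(F_{b,q}(X_b^{(\ell)})-F_{b,q}(X_b^{(s)})\big)$, which has norm at most $3\cdot4^{-q}\|Z_b^{\ell,s}\|$.

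Let
$$\mathcal Z_s=\{u\}\cup\{Z^{\ell,\ell'}:0\le\ell<\ell'\le s\}.$$
These families increase with $s$, and $|\mathcal Z_s|\le1+s(s+1)/2\le2^s$. Let $B_s$ be the event that layer $s$ is loud for some member of $\mathcal Z_s$. By Lemma 6(a),
$$\Pr[B_s\mid\mathcal G_s]\le(2\delta)^s.\tag{11}$$

Let $\sigma$ be the largest $s$ for which $B_s$ occurs, with $\sigma=0$ if none does. If $\sigma\le s$, then no layer above $s$ is loud for any member of $\mathcal Z_s$. So for $s\ge1$, Lemma 6(c) gives
$$Z_m^*\le\Gamma_s(Z)\quad\text{on }\{\sigma\le s\},\text{ for all }Z\in\mathcal Z_s.\tag{12}$$

### 4.4 The bad outcomes carry little weight

Put $W_s=\mathbb E\,w(X_m^{(s)})$, which lies in $(0,1]$. The next bound is proportional to $W_0$, however small $W_0$ may be.

**Lemma 7.** $\ \mathbb E\big[w(X_m)\,u_m^*\,\mathbf 1\{\sigma\ge1\}\big]\le2^{-7}k^{-32}\,W_0$.

*Proof.* **Step 1: bounding the event $\{\sigma=s\}$ in terms of $W_s$.** Fix $0\le\ell<s\le S$. By (12) and (7),
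$$w(X_m^{(\ell)})\,u_m^*\,\mathbf 1\{\sigma=s\}\le16\cdot32^s\,w(X_m^{(s)})\cdot\Gamma_s(Z^{\ell,s})^3\,\Gamma_s(u)\,\mathbf 1_{B_s}.$$

The factor $w(X_m^{(s)})$ is $\mathcal G_s$-measurable. Apply Hölder's inequality to the last three factors, conditionally on $\mathcal G_s$, with exponents $8/3$, $8$ and $2$. By Lemma 6(c) and (11), their product has conditional expectation at most $3(2\delta)^{s/2}$. Hence
$$\mathbb E\big[w(X_m^{(\ell)})\,u_m^*\,\mathbf 1\{\sigma=s\}\big]\le\alpha_sW_s,\qquad\alpha_s=48\cdot32^s(2\delta)^{s/2}.\tag{13}$$

Let $A=\sum_{s=1}^S\alpha_sW_s$. Taking $\ell=0$ in (13) shows that the expectation in the lemma is at most $A$.

**Step 2: bounding $W_\ell$ in terms of $W_0$ and $A$.** Fix $1\le\ell\le S$, and let $Q$ be the event $\{\Gamma_\ell(Z^{0,\ell})=5/4\}$. We have $\Pr[Q\mid\mathcal G_\ell]\ge1/2$, and $X^{(\ell)}$ is $\mathcal G_\ell$-measurable. Therefore
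$$\tfrac12W_\ell\le\mathbb E\big[w(X_m^{(\ell)})\mathbf 1_Q\big].$$

On $Q\cap\{\sigma\le\ell\}$, (12) and (7) give
$$w(X_m^{(\ell)})\le16\,(5/4)^3\,32^\ell\,w(X_m)\le32^{\ell+1}w(X_m).$$
The event $\{\sigma>\ell\}$ contributes at most $A$, by (13) and $u_m^*\ge1$. So
$$W_\ell\le64\cdot32^\ell\,W_0+2A.\tag{14}$$

**Step 3: solving for $A$.** Let
$$\kappa=\sum_{s=1}^S32^s\alpha_s\le48\sum_{s\ge1}\big(1024\sqrt{2\delta}\big)^s\le2^{18}\sqrt\delta\le\tfrac14.$$
Multiply (14) by $\alpha_\ell$ and sum over $\ell$. This gives $A\le64\kappa W_0+2\kappa A$. Hence
$$A\le128\kappa W_0\le2^{25}(2k)^{-32}W_0=2^{-7}k^{-32}W_0.\qquad∎$$

### 4.5 Proof of Proposition 4

The coins have finitely many outcomes, and their law does not depend on $x$. So $\mathbb E\,p_i(X_m)$ is continuous in $x_i$, with right derivative $\mathbb E\langle\nabla p_i(X_m),u_m\rangle$.

On $\{\sigma=0\}$ no layer is loud for $u$, so $\|u_m-e_i\|\le1/4$ by Lemma 6(b). Lemmas 5 and 7 now give
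$$
\begin{aligned}
\mathbb E\langle\nabla p_i(X_m),u_m\rangle
&\ge\frac1{16k}\,\mathbb E\big[w(X_m)\mathbf 1\{\sigma=0\}\big]-6k^2\,\mathbb E\big[w(X_m)\,u_m^*\,\mathbf 1\{\sigma\ge1\}\big]\\
&\ge\frac{W_0}{16k}-7k^2\,\mathbb E\big[w(X_m)\,u_m^*\,\mathbf 1\{\sigma\ge1\}\big]\\
&\ge W_0\Big(\frac1{16k}-\frac7{128\,k^{30}}\Big)>0.
\end{aligned}
$$
This holds at every $x$. A continuous function whose right derivative is everywhere positive is increasing. This proves Proposition 4 and completes the proof of Theorem 1. ∎

## 5. The auction

We use the following transformation of Babaioff, Kleinberg and Slivkins [BKS], in the explicit form stated in [BKS2].

> **Self-resampling theorem.** Let $\mathcal A$ be an ex-post monotone allocation rule for bids $\hat v\in[0,1]^k$, and let $\mu\in(0,1)$. Independently for each $i$, set $\Theta_i=1$ with probability $1-\mu$. Otherwise set $\Theta_i=U_i^{1/(1-\mu)}$, with $U_i$ uniform on $[0,1]$. Run $\mathcal A$ once on the bids $(\Theta_i\hat v_i)_i$. For each click, charge bidder $i$ the amount $\hat v_i$ if $\Theta_i=1$, and $\hat v_i(1-1/\mu)$ otherwise. This mechanism is ex-post truthful, is individually rational in every realization, and has nonnegative expected payments for every click table.

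**Proof of Theorem 2.** Given bids $\hat v$, let $\mathcal A$ run the algorithm of Theorem 1 on the rewards $r_{t,j}=\hat v_j\rho_{t,j}$. Raising $\hat v_i$ raises column $i$ and changes no other column. By monotonicity, $i$'s expected number of clicks $\sum_t\rho_{t,i}\Pr[I_t=i]$ does not decrease. So $\mathcal A$ is ex-post monotone.

Apply the self-resampling theorem with $\mu=1/(2\sqrt T)$. This gives all the claims about incentives and payments.

For welfare, let bids be truthful. Let $j$ maximize $v_j\sum_t\rho_{t,j}$, and call the maximum $\mathrm{OPT}\le T$. Since every $\Theta_i\le1$, the realized welfare is at least the total reward that the bandit algorithm collects. Conditionally on $\Theta$, Theorem 1 shows that this reward has expectation at least
$$\Theta_j\,\mathrm{OPT}-O\big(\sqrt{kT\log k}\big).$$
As $\mathbb E\Theta_j\ge1-\mu$, the welfare regret is at most $\mu T+O(\sqrt{kT\log k})=O(\sqrt{kT\log k})$. ∎

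## 6. Scope

The lower bound of [ACFS] uses binary rewards, so it applies to auctions in which all values equal $1$. Theorems 1 and 2 therefore settle the dependence on $T$, and settle the dependence on $k$ up to a factor $\sqrt{\log k}$. I do not know whether that factor can be removed.

The auction assumes a known upper bound on values, normalized here to $1$. It also inherits the occasional large rebates of self-resampling.
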